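\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\height}{height}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Stanley decompositions in bounded projective dimension]{Stanley decompositions and prime filtrations in bounded projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Stanley depth of a monomial ideal of projective dimension $2$ can be smaller than its depth by an arbitrarily large amount, and that the same happens for Cohen--Macaulay rings $S/I$ with $I$ a monomial ideal of codimension $4$. Thus no function of the projective dimension bounds the codimensions of the spaces needed in a Stanley decomposition, or the heights of the primes needed in a prime filtration. The construction also gives, for every $k$, a $2$-Leray complex which is not $k$-collapsible. On the positive side we prove a bound which is logarithmic in the number of generators.
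\end{abstract}
\maketitle

\section*{Introduction}

Let $S=K[x_1,\ldots,x_n]$ be a polynomial ring over a field $K$, let $I\subset S$ be a monomial ideal, and let $L$ be one of the modules $I$ and $S/I$. A {\em Stanley decomposition} of $L$ is a decomposition of $K$-vector spaces
\[
L=\bigoplus_{i=1}^r u_iK[Z_i],
\]
where $u_i$ is a monomial, $Z_i$ is a set of variables, and $u_iK[Z_i]$ is free over $K[Z_i]$. The largest possible value of $\min_i|Z_i|$ is the {\em Stanley depth} $\sdepth L$. Stanley \cite{St} conjectured that $\sdepth L\geq\depth L$. By the Auslander--Buchsbaum formula this can be written as
\[
n-\sdepth L\leq \pd L. \tag{$*$}
\]
Both sides of $(*)$ are unchanged by polarization; for the left side this is a theorem of Ichim, Katth\"an and Moyano-Fern\'andez \cite{IKM}.

A basic source of Stanley decompositions of $S/I$ are the {\em prime filtrations}, by which we always mean chains of monomial ideals $I=I_0\subset\ldots\subset I_r=S$ with $I_j/I_{j-1}\cong S/P_j$ and $P_j$ prime. The factor $S/P_j$ contributes a summand with $n-|Z_j|=\height P_j$. In this way Herzog and Popescu \cite{HP} obtained $(*)$ for pretty clean rings $S/I$. Soleyman Jahan \cite{SJ} proved that this covers all monomial ideals in three variables. He also observed that for the six-vertex projective plane, in characteristic different from $2$, no prime filtration yields $(*)$. Herzog, Soleyman Jahan and Yassemi \cite{HSY} then established $(*)$ for $S/I$ when $I$ is Cohen--Macaulay of codimension $2$ or Gorenstein of codimension $3$.

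Duval, Goeckner, Klivans and Martin \cite{DGKM} disproved the conjecture by means of a Cohen--Macaulay ring $S/I$ of codimension $12$ for which $(*)$ fails by one. Katth\"an \cite{Ka} conjectured that it never fails by more for $S/I$. Their example also does not decide the case $L=I$, see \cite{KY}. The least that one may hope to save from the conjecture is an inequality
\[
n-\sdepth L\leq f(\pd L)
\]
with some function $f$, however fast growing.

The main result of this paper is that there is no such function, either for ideals or for their residue class rings. In Theorem \ref{ideal} we find, for every $k$, a squarefree monomial ideal with
\[
\pd I=2\qquad\text{and}\qquad n-\sdepth I>k.
\]
This is best possible, since ideals of projective dimension at most $1$ satisfy $(*)$. In Theorem \ref{ring} we find, for every $k$, a squarefree Cohen--Macaulay ideal with
\[
\height I=\pd S/I=4\qquad\text{and}\qquad n-\sdepth S/I>k.
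\]
Every prime filtration of this ring involves a prime of height greater than $k$. In view of \cite{HSY} the only codimension which we leave undecided is $3$. The examples work over every field. They contradict in particular Katth\"an's conjecture and $(*)$ for ideals, but their point is that the projective dimension stays fixed.

In the first section we translate the problem into one about partitioning $d$-Leray complexes into intervals, and we prepare the tools for the construction.

In Section 2 we treat ideals. The result has a consequence in the theory of Helly type theorems. Wegner \cite{W} showed that $d$-collapsible complexes are $d$-Leray, and Matou\v{s}ek and Tancer \cite{MT} found $2d$-Leray complexes which are not $(3d-1)$-collapsible. Their work leaves open whether the collapsibility number is bounded in terms of the Leray number. By Corollary \ref{collapse} it is unbounded even for $2$-Leray flag complexes.

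In Section 3 we refine the construction to obtain the Cohen--Macaulay rings. In the last section we show that $(*)$ does hold up to a factor which is logarithmic in the number of generators of $I$, see Proposition \ref{upper}.

Gluing many copies of a complex and applying the pigeonhole principle is the strategy of \cite{DGKM}, where each new copy increases the codimension. Arranging copies along a hypergraph of large girth is a familiar device in Ramsey theory, see \cite{NR}. The step from ideals to rings, in which one nonface is replaced by two, was suggested by the step from complements to unions in the work of G\"o\"os, Kiefer and Yuan \cite{GKY} on unambiguous automata.

\section{Interval partitions and Leray complexes}

Let $V$ be a finite set. For $R\subseteq F\subseteq V$ we call $[R,F]=\{X: R\subseteq X\subseteq F\}$ an {\em interval} with {\em base} $R$. A {\em packing} is a family of pairwise disjoint intervals. A {\em $k$-partition} of a collection of subsets of $V$ is a packing whose union is this collection and whose bases have at most $k$ elements.

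In a simplicial complex $\Delta$ on $V$ every element of $V$ is assumed to be a vertex. We write $\Delta|_W$ for the subcomplex induced on $W\subseteq V$. The complex is {\em flag} if all its minimal nonfaces have two elements. For $d\geq 1$ we say that $\Delta$ is {\em $d$-Leray} if
\[
H_i(\Delta|_W;K)=0\quad\text{for all $i\geq d$, all $W\subseteq V$ and all fields $K$.}
\]
The join of a $d$-Leray complex $\Delta$ with a simplex is $d$-Leray, because each of its induced subcomplexes is a cone or an induced subcomplex of $\Delta$.

Suppose that $\Delta$ is not a simplex. Let $S=K[x_v:v\in V]$, $n=|V|$ and $x_G=\prod_{v\in G}x_v$. The Alexander dual of the Stanley--Reisner ideal of $\Delta$ is
\[
J_\Delta=(x_{V\setminus F}: F\in\Delta)=\bigcap_{N}(x_v:v\in N),
\]
where $N$ runs through the minimal nonfaces of $\Delta$. The following dictionary is standard.

\begin{Lemma}\label{dict}
\begin{enumerate}
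\item[(a)] If $\Delta$ is $d$-Leray, then $\pd J_\Delta=\reg K[\Delta]\leq d$.
\item[(b)] If $n-\sdepth J_\Delta\leq k$, then $\Delta$ has a $k$-partition.
\item[(c)] If $n-\sdepth S/J_\Delta\leq k$, then the set of nonfaces of $\Delta$ has a $k$-partition.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (a) the equality is Terai's theorem. The inequality follows from Hochster's formula, by which $\reg K[\Delta]$ is the largest $i$ such that $\widetilde H_{i-1}(\Delta|_W;K)\neq0$ for some $W$. For both results see \cite[Section 8.1]{HH}.

A space $uK[Z]$ contains a squarefree monomial only if $u=x_G$ for some $G$. In this case, regarding $Z$ as a subset of $V$, it contains $x_{V\setminus X}$ if and only if $X\in[V\setminus(G\cup Z),V\setminus G]$. The base of this interval has at most $n-|Z|$ elements. Since $x_{V\setminus X}\in J_\Delta$ if and only if $X\in\Delta$, we get (b) and (c).
\end{proof}

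Next we need a way of gluing complexes which keeps the Leray property.

\begin{Lemma}\label{glue}
Let $d\geq2$, and let $\Delta$ be the union of subcomplexes $B_z$ indexed by the nodes of a finite graph $\Gamma$. Assume that
\begin{enumerate}
\item[(i)] each $B_z$ is $d$-Leray;
\item[(ii)] $B_z\cap B_{z'}$ is $(d-1)$-Leray for each edge $zz'$ of $\Gamma$;
\item[(iii)] for each $\sigma\in\Delta$ with $|\sigma|\geq d-1$, the set $\{z:\sigma\in B_z\}$ induces a tree in $\Gamma$.
\end{enumerate}
Then $\Delta$ is $d$-Leray.
\end{Lemma}

\begin{proof}
The hypotheses pass to induced subcomplexes, so it suffices to show that $H_i(\Delta)=0$ for $i\geq d$, with coefficients in any field. Orient the edges of $\Gamma$, and consider the sequence of simplicial chain groups
\[
0\to\bigoplus_{zz'}C_q(B_z\cap B_{z'})\to\bigoplus_z C_q(B_z)\to C_q(\Delta)\to0,
\]
where the first map is the difference of the two inclusions and the second is the sum. These maps commute with the boundary operators. The sequence is the direct sum, over the $q$-dimensional faces $\sigma$ of $\Delta$, of the augmented chain complexes of the graphs induced on $\{z:\sigma\in B_z\}$. By (iii) it is exact for $q\geq d-2$.

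Replacing all chain groups of degree less than $d-2$ by zero, we obtain a short exact sequence of complexes, and the homology in degrees $\geq d-1$ has not changed. Hence for $i\geq d$ there is an exact sequence
\[
\bigoplus_zH_i(B_z)\to H_i(\Delta)\to\bigoplus_{zz'}H_{i-1}(B_z\cap B_{z'}).
\]
Its outer terms vanish by (i) and (ii).
\end{proof}

The graphs along which we glue are the following.

\begin{Definition}
Let $\Omega$ be a finite set and $t\geq2$. An {\em $(\Omega,t)$-configuration} consists of a nonempty finite set $M$ of {\em points} and, for each $\alpha\in\Omega$, a partition of $M$ into sets of size $t$, called the {\em lines of type $\alpha$}. Lines of different types are regarded as different. The {\em incidence graph} has the points and the lines as nodes, each line being joined to its points. The configuration is {\em sparse} if this graph has no cycle of length at most $17$.
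\end{Definition}

\begin{Lemma}\label{sparse}
Let $\Omega\neq\emptyset$ and let $t\geq2$ be a power of $2$. Then there is a sparse $(\Omega,t)$-configuration whose number of points is a power of $2$ and is at most $(t|\Omega|)^{32}$.
\end{Lemma}

\begin{proof}
Choose $q=t^r$ with $r\geq1$ and $|\Omega|\leq q\leq t|\Omega|$. Then $\FF_t\subseteq\FF_q$, and we may assume that $\Omega\subseteq\FF_q$. Let $M$ be the group of $2\times2$ matrices over $\FF_q[\lambda]/(\lambda^9)$ which are congruent to the identity modulo $\lambda$. It has $q^{32}$ elements. For $\alpha\in\Omega$ put
\[
E_\alpha=\begin{pmatrix}\alpha\\1\end{pmatrix}\begin{pmatrix}1&-\alpha\end{pmatrix}.
\]
Then $E_\alpha^2=0$, whereas $E_{\alpha_1}\cdots E_{\alpha_s}\neq0$ if consecutive indices are different. So $\{1+c\lambda E_\alpha:c\in\FF_t\}$ is a subgroup of order $t$, and we take its left cosets as the lines of type $\alpha$.

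The incidence graph is bipartite. A cycle of length $2s\leq16$ would give an equation
\[
(1+c_1\lambda E_{\alpha_1})\cdots(1+c_s\lambda E_{\alpha_s})=1
\]
with all $c_i\neq0$ and $\alpha_i\neq\alpha_{i+1}$. But the coefficient of $\lambda^s$ on the left is nonzero.
\end{proof}

Let $\Gamma$ be the incidence graph of a sparse configuration. We call a set of nodes {\em small} if any two of its nodes are joined, inside this set, by a path of length at most $4$. Two nodes of $\Gamma$ are joined by at most one such path. Hence an intersection of small sets is small. Moreover, a connected graph of diameter $D$ which is not a tree has a cycle of length at most $2D+1$. Therefore every connected subgraph of $\Gamma$ of diameter at most $8$ is a tree. In particular a nonempty small set induces a tree.

\section{Monomial ideals of projective dimension two}

In this section we construct $2$-Leray complexes without $k$-partitions. The idea is to produce many sets, each with a distinguished element, in such a way that disjoint intervals with small bases are forced to ignore most of the distinguished elements.

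\begin{Definition}
A {\em pointed set} in $V$ is a pair $(T,v)$ with $v\in T\subseteq V$. It is {\em $k$-detected} by a packing $\cP$ if $T$ belongs to an interval $[R,F]$ of $\cP$ with $v\in R$ and $|R|\leq k$. For a nonempty finite family $\cT$ of pointed sets, with repetitions allowed, we denote by $\rho_k(\cT)$ the largest proportion of its members which are $k$-detected by a single packing.
\end{Definition}

Clearly $\rho_0(\cT)=0$. We now describe the construction which will be used in this section and in the next one.

Let $\Delta$ be a complex on $V$, and $\cT$ a family of pointed sets in $V$. Take a sparse $(\cT,t)$-configuration with point set $M$ and incidence graph $\Gamma$. Suppose we are given a set $V'$ and, for each $j\in M$, an injective map $V\to V'$, $u\mapsto u_j$. We write $X_j$ for the image of $X\subseteq V$. We require that $V'=\bigcup_jV_j$, and that for any two distinct points $i,j$ on a line of type $(T,v)$ one has
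\begin{equation}\label{cond}
T_i\cap V_j\subseteq T_j\qquad\text{and}\qquad v_i\notin V_j.
\end{equation}
For a line $e$ of type $(T,v)$ and a point $j$ we set
\[
U_e=\bigcup_{i\in e}T_i,\qquad U_j=V_j\cup\bigcup_{e\ni j}U_e,\qquad A_j=U_j\setminus V_j.
\]
Let $B_j$ be the join of the $j$-th copy of $\Delta$ with the simplex on $A_j$, that is,
\[
B_j=\{X_j\cup Y:\ X\in\Delta,\ Y\subseteq A_j\}.
\]
It is a complex on $U_j$. The result of the construction is the pair
\[
\Delta'=\bigcup_{j\in M}B_j,\qquad \cT'=\big((T_j\cup A_j,\,v_j)\big)_{(T,v)\in\cT,\ j\in M}.
\]

\begin{Lemma}\label{count}
For all $k\geq 0$ one has $\rho_{k+1}(\cT')\leq\rho_k(\cT)+1/t$.
\end{Lemma}

\begin{proof}
Let $\cP$ be a packing in $V'$. Suppose that $(T_j\cup A_j,v_j)$ is $(k+1)$-detected, and let $[R,F]\in\cP$ be the interval containing $T_j\cup A_j$. We distinguish two cases.

(i) $R\cap A_j\neq\emptyset$. The nonempty preimages of the intervals of $\cP$ under the map $X\mapsto X_j\cup A_j$ form a packing $\cP_j$ in $V$. The preimage of $[R,F]$ contains $T$, and its base corresponds to $R\cap V_j$. So this base contains $v$ and has at most $k$ elements. Thus $(T,v)$ is $k$-detected by $\cP_j$. For each fixed $j$ this happens for a proportion at most $\rho_k(\cT)$ of the members of $\cT$.

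(ii) $R\cap A_j=\emptyset$. Let $e$ be the line of type $(T,v)$ through $j$. By (\ref{cond}) we have $U_e\cap V_j=T_j$, and therefore
\[
R\subseteq T_j\subseteq U_e\subseteq T_j\cup A_j\subseteq F.
\]
Hence $[R,F]$ is the unique interval of $\cP$ containing $U_e$. If case (ii) occurred for the same member of $\cT$ and another point $i\in e$, we would get the same interval. Then $v_i\in R\subseteq V_j$, contradicting (\ref{cond}). So for each fixed member of $\cT$ this case occurs for at most one point on each line of that type, that is, for a proportion at most $1/t$ of the points.

Adding the two proportions gives the assertion.
\end{proof}

For $\sigma\subseteq V'$ let $\Gamma(\sigma)$ be the set of all nodes $z$ of $\Gamma$, points and lines, with $\sigma\subseteq U_z$.

\begin{Lemma}\label{leray}
Let $d\in\{2,3\}$ and let $\Delta$ be $d$-Leray. Assume that
\begin{enumerate}
\item[(a)] for each line $e$ the complex $B_e=B_j|_{U_e}$ is the same for all $j\in e$, and is $1$-Leray;
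\item[(b)] $\Gamma(\sigma)$ is small for each $\sigma\in\Delta'$ with $|\sigma|\geq d-1$.
\end{enumerate}
Then $\Delta'$ is $d$-Leray, and $\Delta'|_{U_j}=B_j$ for all $j\in M$.
\end{Lemma}

\begin{proof}
Let $\sigma$ be as in (b). If $j\in e$ are adjacent nodes of $\Gamma(\sigma)$, then by (a) we have $\sigma\in B_j$ if and only if $\sigma\in B_e$. Since $\Gamma(\sigma)$ is connected and $\sigma$ belongs to some $B_j$, it follows that $\{z:\sigma\in B_z\}=\Gamma(\sigma)$. This gives the second assertion, which is trivial for faces with at most one element. It also gives condition (iii) of Lemma \ref{glue}. Conditions (i) and (ii) hold since $B_j$ is the join of a copy of $\Delta$ with a simplex, and since $B_j\cap B_e=B_e$ for $j\in e$.
\end{proof}

To check condition (b) we use the following sets. For $u\in V$ and $i\in M$ let $\Gamma(u,i)$ consist of the point $i$, the lines through $i$ whose type $(T,v)$ satisfies $u\in T$, and all points on these lines. This set is small. By the definition of the sets $U_z$, for $w\in V'$ we have
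\begin{equation}\label{star}
\Gamma(\{w\})=\bigcup_{(u,i):\ u_i=w}\Gamma(u,i).
\end{equation}

The simplest choice is to take disjoint copies, that is, $V'=V\times M$ and $u_j=(u,j)$. Then (\ref{cond}) holds trivially.

\begin{Proposition}\label{step2}
Let $\Delta$ be a $2$-Leray flag complex, and suppose that $T\in\Delta$ for all $(T,v)\in\cT$. If the copies are disjoint, then $\Delta'$ and $\cT'$ have the same properties, and $\Delta'|_{U_j}=B_j$ for all $j$.
\end{Proposition}

\begin{proof}
The sets $T_j\cup A_j$ are faces of $B_j$. If $e$ is the line of type $(T,v)$ through $j$, then $U_e\subseteq T_j\cup A_j$, so that $B_j|_{U_e}$ is the full simplex on $U_e$. By (\ref{star}) each $\Gamma(\{w\})$ is small, hence so is $\Gamma(\sigma)=\bigcap_{w\in\sigma}\Gamma(\{w\})$ for $\sigma\neq\emptyset$. Thus Lemma \ref{leray} applies with $d=2$.

It remains to show that $\Delta'$ is flag. Let $|\sigma|\geq2$, and suppose that all two-element subsets of $\sigma$ are faces. The small sets $\Gamma(\{w\})$, $w\in\sigma$, meet pairwise. So their union induces a graph of diameter at most $8$, which is a tree. Pairwise intersecting subtrees of a tree have a common node. Hence $\sigma\subseteq U_z$ for some node $z$, and therefore $\sigma\subseteq U_j$ for some point $j$. Since $\Delta'|_{U_j}=B_j$ is flag, we get $\sigma\in\Delta'$.
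\end{proof}

\begin{Theorem}\label{faces}
For every $k\geq1$ there is a $2$-Leray flag complex with at most $(8k)^{33^k}$ facets which has no $k$-partition.
\end{Theorem}

\begin{proof}
Let $t$ be the power of $2$ with $2k<t\leq4k$. Let $\Delta^{(0)}$ consist of two isolated vertices $a,b$, and let $\cT^{(0)}$ consist of $(\{a\},a)$ and $(\{b\},b)$. We apply Proposition \ref{step2} $k$ times, using configurations from Lemma \ref{sparse} with point sets $M_1,\ldots,M_k$. This gives $2$-Leray flag complexes $\Delta^{(l)}$ and families $\cT^{(l)}$ for $l\leq k$. By Lemma \ref{count},
\[
\rho_k(\cT^{(k)})\leq k/t<1/2.
\]

For $s\in M_1\times\cdots\times M_k$, the composition of the $k$ corresponding maps $X\mapsto X_j\cup A_j$ has the form $X\mapsto X_s\cup A_s$. Here $u\mapsto u_s$ is injective and $A_s$ is disjoint from its image. Since $\Delta'|_{U_j}=B_j$ at each step, we have
\begin{equation}\label{copy}
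X_s\cup A_s\in\Delta^{(k)}\quad\text{if and only if}\quad X\in\Delta^{(0)}.
\end{equation}
The family $\cT^{(k)}$ has two members for each $s$, namely $(A_s\cup\{a_s\},a_s)$ and $(A_s\cup\{b_s\},b_s)$.

Assume that $\Delta^{(k)}$ has a $k$-partition. Then there is an $s$ for which neither of these two members is $k$-detected. So the base of the interval containing the face $A_s\cup\{a_s\}$ does not contain $a_s$, and hence this interval contains $A_s$. The same is true for the interval containing $A_s\cup\{b_s\}$. Thus the two intervals coincide. As an interval is closed under unions, it follows that $A_s\cup\{a_s,b_s\}\in\Delta^{(k)}$. This contradicts (\ref{copy}).

Finally, by induction every facet of $\Delta^{(l)}$ is the underlying set of a member of $\cT^{(l)}$. By Lemma \ref{sparse} the numbers $m_l=|\cT^{(l)}|$ satisfy $tm_{l+1}\leq(tm_l)^{33}$. Since $tm_0\leq8k$, we obtain the bound on the number of facets.
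\end{proof}

Before we draw the algebraic conclusion we recall why nothing of this kind happens in projective dimension $1$.

\begin{Lemma}\label{pd1}
If $I\neq0$ is a monomial ideal with $\pd I\leq1$, then $\sdepth I\geq n-1$.
\end{Lemma}

\begin{proof}
We use induction on the number $m$ of minimal generators $u_1,\ldots,u_m$, the case $m=1$ being clear. The relation module is free of rank $m-1$, and it has a basis of relations each of which involves only two generators, with monomial coefficients. So some generator, say $u_m$, occurs in at most one of them. Let $I'=(u_1,\ldots,u_{m-1})$. Then $I':u_m=(w)$ for a monomial $w\neq1$, and $I/I'\cong S/(w)$. It follows that $\pd I'\leq1$. Since $S/(w)$ has a prime filtration with primes of height $1$, the assertion follows from the induction hypothesis.
\end{proof}

Now we obtain our first main result.

\begin{Theorem}\label{ideal}
For every $k\geq1$ there are an $n$ and a squarefree monomial ideal $I\subset K[x_1,\ldots,x_n]$ such that, for every field $K$,
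\[
\depth I=n-2\qquad\text{and}\qquad\sdepth I<n-k.
\]
Moreover $I$ may be taken to be the vertex cover ideal of a graph.
\end{Theorem}

\begin{proof}
Let $I=J_\Delta$ with $\Delta$ as in Theorem \ref{faces}. Lemma \ref{dict} gives $\pd I\leq2$ and $\sdepth I<n-k$, and then $\pd I=2$ by Lemma \ref{pd1}. Since $\Delta$ is flag, $I$ is the intersection of the ideals $(x_u,x_v)$ over the nonedges $\{u,v\}$ of $\Delta$. So it is the vertex cover ideal of the graph of nonedges.
\end{proof}

Recall from \cite{W} that a complex is {\em $k$-collapsible} if all its faces can be removed by a sequence of steps of the following kind: one chooses a face $R$ with $|R|\leq k$ which lies in a unique facet $F$, and removes $[R,F]$. The removed intervals form a $k$-partition. Likewise, a Stanley decomposition $K[\Delta]=\bigoplus u_iK[Z_i]$ with all $\deg u_i\leq k$ gives a $k$-partition of $\Delta$, by restriction to the squarefree monomials. Hence Theorem \ref{faces} also implies

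\begin{Corollary}\label{collapse}
For every $k$ there is a $2$-Leray flag complex $\Delta$ which is not $k$-collapsible. Its Stanley--Reisner ring has regularity at most $2$, but each Stanley decomposition of this ring has a summand $uK[Z]$ with $\deg u>k$.
\end{Corollary}

\section{Cohen--Macaulay ideals of codimension four}

For residue class rings we have to partition the nonfaces. So the pointed sets must now be nonfaces, while the sets $A_j$ must remain faces. We achieve this by letting all copies on a line share the minimal nonface contained in $T$.

\begin{Definition}
The pair $(\Delta,\cT)$ is {\em marked} if $V$ is partitioned into two-element nonfaces of $\Delta$, called the {\em marked pairs}, such that for each $(T,v)\in\cT$ the following holds: $T$ contains exactly one minimal nonface $N(T)$, this nonface is a marked pair, and $v\notin N(T)$.
\end{Definition}

Let $(\Delta,\cT)$ be marked, and let $t\geq 2$ be a power of $2$. We build a configuration in two stages. By Lemma \ref{sparse} there is a sparse $(\cT,t)$-configuration, the {\em inner} one, whose number $t'$ of points is a power of $2$. By the same lemma there is a sparse configuration, the {\em outer} one, whose types are the marked pairs and whose lines have $t'$ points. Let $M$ be its point set and $\Lambda$ its incidence graph. To avoid confusion we call its lines of type $N$ the {\em $N$-clusters}. As $\Lambda$ has no cycles of length $4$ or $6$, we have:
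\begin{enumerate}
\item[(C1)] two distinct points lie in at most one common cluster;
\item[(C2)] if three distinct points lie pairwise in common clusters, then these three clusters coincide.
\end{enumerate}

We identify each $N$-cluster with the point set of the inner configuration, and we place in it the inner lines of those types $(T,v)$ for which $N(T)=N$. Altogether this gives a $(\cT,t)$-configuration on $M$, and from now on ``line'' refers to this configuration. Let $\Gamma$ be its incidence graph. There is a graph homomorphism $\pi\colon\Gamma\to\Lambda$ which fixes the points and sends each line to the cluster in which it was placed.

This configuration is sparse. Indeed, consider a cycle of length at most $17$ in $\Gamma$. Its image is a closed walk in $\Lambda$ which passes through each of its points only once. If the two lines of the cycle at some point had different images, this walk would contain a cycle, which is impossible. So all l  lines of the cycle were placed in the same cluster. This is also impossible, since the inner configuration is sparse.

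Let $V'$ be obtained from $V\times M$ by identifying $(u,i)$ with $(u,j)$ whenever $i$ and $j$ lie in the same $N$-cluster, where $N$ is the marked pair containing $u$. Let $u_j$ be the class of $(u,j)$. The sets $N_j$ partition $V'$, and they correspond bijectively to the clusters. We take them as the marked pairs of $V'$. If $i\neq j$ lie on a line of type $(T,v)$, then by (C1)
\begin{equation}\label{share}
V_i\cap V_j=N(T)_i=N(T)_j.
\end{equation}
Hence (\ref{cond}) holds, and the construction of Section 2 gives a pair $(\Delta',\cT')$.

\begin{Lemma}\label{local}
\begin{enumerate}
\item[(a)] The marked pairs of $V'$ are nonfaces of $\Delta'$.
\item[(b)] If $w,w'\in V'$ belong to different marked pairs, then $\Gamma(\{w,w'\})$ is small.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Consider the marked pair corresponding to an $N$-cluster $C$, where $N=\{u,u'\}$, and suppose that it is contained in $U_j$. It suffices to show that $j\in C$, since then the pair equals $N_j$, which is not in $B_j$.

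Assume that $j\notin C$. By (\ref{star}) there are $i,i'\in C$ with $j\in\Gamma(u,i)\cap\Gamma(u',i')$. So $j$ lies on a line $e\in\Gamma(u,i)$ and on a line $e'\in\Gamma(u',i')$. By (C2) we have $i=i'$, and then $e=e'$ since $\Gamma$ has no cycle of length $4$. Thus the type $(T,v)$ of $e$ satisfies $N\subseteq T$, which forces $N=N(T)$. Hence $e\subseteq C$ and $j\in C$, a contradiction.

(b) Let $C\neq C'$ be the clusters corresponding to the two marked pairs, and let $w$ and $w'$ be copies of $u$ and $u'$, respectively. We may assume that $\Gamma(\{w,w'\})$ is nonempty. Let $z$ be any of its nodes. By (\ref{star}) there are $i\in C$ and $i'\in C'$ with
\[
z\in\Gamma(u,i)\cap\Gamma(u',i').
\]
So there is a walk from $i$ through $z$ to $i'$ whose two halves have length at most $2$. Applying $\pi$ and adding one step at each end, we obtain a walk of length at most $6$ from $C$ to $C'$ in $\Lambda$. It contains a path from $C$ to $C'$, and by sparseness there is only one such path of length at most $6$. Let $p\in C$ and $p'\in C'$ be the neighbors of $C$ and $C'$ on this path. They do not depend on $z$.

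We claim that $z\in\Gamma(u,p)$. Since $p$ is a point of the walk, it is one of $i$, $z$ and $i'$. The claim is clear in the first two cases, so assume that $p=i'$ and $p\notin\{i,z\}$.

If $z$ is a line, then it passes through $p$, and its type $(T,v)$ satisfies $u\in T$ because $z\in\Gamma(u,i)$. Hence $z\in\Gamma(u,p)$.

If $z$ is a point, then it lies on a line $e'$ through $p$. Either $z=i$, or the three distinct points $i,z,p$ lie pairwise in common clusters. By (C1) in the first case and (C2) in the second, $\pi(e')=C$. So the type $(T,v)$ of $e'$ satisfies $u\in N(T)\subseteq T$, and again $z\in\Gamma(u,p)$.

This proves the claim, and by symmetry $z\in\Gamma(u',p')$. Together with (\ref{star}) we get $\Gamma(\{w,w'\})=\Gamma(u,p)\cap\Gamma(u',p')$, which is small.
\end{proof}

\begin{Proposition}\label{step3}
If $(\Delta,\cT)$ is marked and $\Delta$ is $3$-Leray, then $(\Delta',\cT')$ is marked and $\Delta'$ is $3$-Leray. Moreover $\Delta'|_{U_j}=B_j$ for all $j$.
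\end{Proposition}

\begin{proof}
Let $e$ be a line of type $(T,v)$ and $j\in e$. Since $U_e\cap V_j=T_j$, the complex $B_j|_{U_e}$ consists of the subsets of $U_e$ which do not contain $N(T)_j$. By (\ref{share}) it does not depend on $j$. It is the join of two isolated vertices with a simplex, and so it is $1$-Leray.

Let $\sigma\in\Delta'$ with $|\sigma|\geq2$. By Lemma \ref{local}(a) its vertices belong to different marked pairs. As $\Gamma(\sigma)$ is the intersection of the sets $\Gamma(\{w,w'\})$ over the two-element subsets of $\sigma$, it is small by Lemma \ref{local}(b). Now Lemma \ref{leray} shows that $\Delta'$ is $3$-Leray and that $\Delta'|_{U_j}=B_j$. The last equality implies that $N(T)_j$ is the only minimal nonface of $\Delta'$ contained in $T_j\cup A_j$. Since $v_j\notin N(T)_j$, the new pair is marked.
\end{proof}

\begin{Theorem}\label{nonfaces}
For every $k\geq1$ there is a $3$-Leray complex whose set of nonfaces has no $k$-partition.
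\end{Theorem}

\begin{proof}
Let $\Delta^{(0)}$ be the $4$-cycle with minimal nonfaces $\{a,b\}$ and $\{c,d\}$, and let $\cT^{(0)}$ consist of
\[
(\{a,c,d\},a),\quad(\{b,c,d\},b),\quad(\{a,b,c\},c),\quad(\{a,b,d\},d).
\]
This pair is marked, and $\Delta^{(0)}$ is $3$-Leray. We apply Proposition \ref{step3} $k$ times, where $t>4k$ is a power of $2$. We obtain a $3$-Leray complex $\Delta^{(k)}$ and a family $\cT^{(k)}$, and $\rho_k(\cT^{(k)})<1/4$ by Lemma \ref{count}. With the notation from the proof of Theorem \ref{faces}, the equivalence (\ref{copy}) holds again, and $\cT^{(k)}$ has four members $(T_s\cup A_s,v_s)$ for each $s$.

Assume that the nonfaces of $\Delta^{(k)}$ have a $k$-partition. Then there is an $s$ for which none of the four members is $k$-detected. Put $W=A_s\cup\{a_s,b_s,c_s,d_s\}$. The nonface $W\setminus\{b_s\}$ lies in an interval whose base does not contain $a_s$, so this interval contains $W\setminus\{a_s,b_s\}$. The same holds for the interval containing $W\setminus\{a_s\}$. Hence the two intervals coincide, and therefore contain $W$.

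We have shown that the base $R$ of the interval containing $W$ is disjoint from $\{a_s,b_s\}$. In the same way it is disjoint from $\{c_s,d_s\}$. Thus $R\subseteq A_s$, and $R$ is a face by (\ref{copy}). But $R$ belongs to an interval of nonfaces, a contradiction.
\end{proof}

This gives our second main result.

\begin{Theorem}\label{ring}
For all integers $c\geq4$ and $k$ there are an $n$ and a squarefree monomial ideal $I\subset S=K[x_1,\ldots,x_n]$ of height $c$ such that, for every field $K$,
\begin{enumerate}
\item[(a)] $S/I$ is Cohen--Macaulay, so that $\depth S/I=n-c$;
\item[(b)] $\sdepth S/I<n-k$;
\item[(c)] every prime filtration of $S/I$ has a factor $S/P$ with $\height P>k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume that $k\geq c$. Let $\Delta$ be as in Theorem \ref{nonfaces}, with $n$ vertices. Then $n>k$, since otherwise the one-element intervals would form a $k$-partition of the nonfaces. Let $\Sigma$ be obtained from $\Delta$ by adding all sets with fewer than $c$ elements. Then $\Sigma$ is not a simplex. The added faces have dimension at most $c-2$, so they do not change the homology of any induced subcomplex in degrees $\geq c-1$. As $c-1\geq3$, the complex $\Sigma$ is $(c-1)$-Leray.

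Let $I=J_\Sigma$. All nonfaces of $\Sigma$ have at least $c$ elements. Together with Lemma \ref{dict}(a) this gives
\[
c\leq\height I\leq\pd S/I=\pd I+1\leq c,
\]
which proves (a). A $k$-partition of the nonfaces of $\Sigma$ would extend, by one-element intervals, to a $k$-partition of the nonfaces of $\Delta$. So (b) follows from Lemma \ref{dict}(c). Finally, (c) follows from (b), applied to the Stanley decomposition which is induced by the filtration, see \cite[Section 2]{SJ}.
\end{proof}

By \cite{HSY} the theorem fails for $c=2$. We do not know whether it holds for $c=3$, nor whether $(*)$ holds for all Cohen--Macaulay rings $S/I$ of codimension $3$.

\section{A bound in terms of the number of generators}

Our examples have very many generators, and we conclude by showing that this cannot be avoided. The proof is the greedy covering argument. It is used in a similar way for decision trees by Knop, Lovett, McGuire and Yuan \cite{KLMY}.

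\begin{Proposition}\label{upper}
Let $0\neq I\subsetneq S$ be a monomial ideal with $m$ minimal generators, and suppose that $\pd S/I\leq p$. Then
\begin{enumerate}
\item[(a)] $S/I$ has a prime filtration all of whose primes have height at most $1+p\ln m$; in particular $n-\sdepth S/I\leq1+p\ln m$;
\item[(b)] $n-\sdepth I\leq p\ln m$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use induction on the sum of the degrees of the minimal generators. Since $\height I\leq p$, the ideal $I$ is contained in an ideal generated by at most $p$ variables. So some variable $x$ divides at least $m/p$ of the generators. Let $S'$ be the polynomial ring in the other variables and $I'=I\cap S'$. We have an exact sequence and a decomposition of vector spaces
\[
0\to S/(I:x)\to S/I\to S'/I'\to0,\qquad I=x(I:x)\oplus I'.
\]
It suffices to treat the pieces separately.

If $I:x=S$, the first pieces cause no difficulty. Otherwise $I:x$ has at most $m$ generators, and $\depth S/(I:x)\geq\depth S/I$ by a result of Rauf \cite{R}. So the induction hypothesis gives the required bounds for $I:x$.

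If $I'=0$, then $S'/I'=S/(x)$ contributes one prime of height $1$. Otherwise let $m'\leq(1-1/p)m$ be the number of generators of $I'$. The part of $x$-degree $0$ of the minimal multigraded free resolution of $S/I$ is a free resolution of $S'/I'$ over $S'$. Hence $\pd_{S'}S'/I'\leq p$, and the induction hypothesis applies to $I'$. In passing from $S'$ to $S$ the heights of the primes and the codimensions of the Stanley spaces increase by one. This is compensated by the inequality $p\ln m'\leq p\ln m-1$.
\end{proof}

Combining this with the estimate in Theorem \ref{faces} we get

\begin{Corollary}
Let $g(m)$ be the maximum of $n-\sdepth I$ over all $n$ and all nonzero monomial ideals $I$ with at most $m$ generators and $\pd I\leq2$. Then for all sufficiently large $m$,
\[
\tfrac14\ln\ln m\leq g(m)\leq3\ln m.
\]
\end{Corollary}

\begin{proof}
The upper bound is Proposition \ref{upper}(b) with $p=3$. For the lower bound let $k=\lceil\frac14\ln\ln m\rceil$. The minimal generators of the ideal constructed for Theorem \ref{ideal} correspond to the facets of the complex in Theorem \ref{faces}. Since $\ln33<4$, we have $(8k)^{33^k}\leq m$ for large $m$.
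\end{proof}

\begin{thebibliography}{99}

\bibitem{DGKM} A.~M.~Duval, B.~Goeckner, C.~J.~Klivans, J.~L.~Martin, A non-partitionable Cohen--Macaulay simplicial complex, Adv. Math. {\bf 299} (2016), 381--395.

\bibitem{GKY} M.~G\"o\"os, S.~Kiefer, W.~Yuan, Lower bounds for unambiguous automata via communication complexity, Proceedings of ICALP 2022.

\bibitem{HH} J.~Herzog, T.~Hibi, {\em Monomial Ideals}, Graduate Texts in Mathematics {\bf 260}, Springer, 2011.

\bibitem{HP} J.~Herzog, D.~Popescu, Finite filtrations of modules and shellable multicomplexes, Manuscripta Math. {\bf 121} (2006), 385--410.

\bibitem{HSY} J.~Herzog, A.~Soleyman Jahan, S.~Yassemi, Stanley decompositions and partitionable simplicial complexes, J. Algebraic Combin. {\bf 27} (2008), 113--125.

\bibitem{IKM} B.~Ichim, L.~Katth\"an, J.~J.~Moyano-Fern\'andez, The behavior of Stanley depth under polarization, J. Combin. Theory Ser. A {\bf 135} (2015), 332--347.

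\bibitem{Ka} L.~Katth\"an, Betti posets and the Stanley depth, Arnold Math. J. {\bf 2} (2016), 267--276.

\bibitem{KY} M.~T.~Keller, S.~J.~Young, Combinatorial reductions for the Stanley depth of $I$ and $S/I$, arXiv:1702.00781.

\bibitem{KLMY} A.~Knop, S.~Lovett, S.~McGuire, W.~Yuan, Log-rank and lifting for AND-functions, Proceedings of STOC 2021.

\bibitem{MT} J.~Matou\v{s}ek, M.~Tancer, Dimension gaps between representability and collapsibility, Discrete Comput. Geom. {\bf 42} (2009), 631--639.

\bibitem{NR} J.~Ne\v{s}et\v{r}il, V.~R\"odl, A short proof of the existence of highly chromatic hypergraphs without short cycles, J. Combin. Theory Ser. B {\bf 27} (1979), 225--227.

\bibitem{R} A.~Rauf, Depth and Stanley depth of multigraded modules, Comm. Algebra {\bf 38} (2010), 773--784.

\bibitem{SJ} A.~Soleyman Jahan, Prime filtrations of monomial ideals and polarizations, J. Algebra {\bf 312} (2007), 1011--1032.

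\bibitem{St} R.~P.~Stanley, Linear Diophantine equations and local cohomology, Invent. Math. {\bf 68} (1982), 175--193.

\bibitem{W} G.~Wegner, $d$-collapsing and nerves of families of convex sets, Arch. Math. (Basel) {\bf 26} (1975), 317--321.

\end{thebibliography}

\end{document}
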